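\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wdeg}{wdeg}

\begin{document}

\title{Isospectral Approach to the Irreducibility of Painlev\'e Equations:\\ the String Equations and Cosgrove's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The string equation $[P,Q]=\eps$ for ordinary differential operators of coprime orders $p,q\ge2$ is an isomonodromic deformation equation, which is the first Painlev\'e equation when $\{p,q\}=\{2,3\}$. For all other orders and all values of the parameters, it is proved that no solution is algebraic, and that the transcendence degree of a solution over any differential field is either zero or at least four. Hence no solution can be expressed by classical functions, the six Painlev\'e transcendents, or solutions of any other equations of order at most three. In particular, Cosgrove's fourth order equation F-VI is irreducible, as he conjectured. Its distinct solutions are also shown to be algebraically independent.
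\end{abstract}

\section{Introduction}\label{s1}

A solution of a differential equation is regarded as a new transcendent if it cannot be obtained by solving linear equations and equations of lower order. For the first Painlev\'e equation $y''=6y^2+t$, this property was established by Nishioka \cite{Nis1} and Umemura \cite{Ume}. Let $K$ be a differential field containing $\C(t)$, and let $K\langle y\rangle$ be the field generated over $K$ by a solution and its derivatives. They showed that $\trdeg_KK\langle y\rangle$ is $0$ or $2$, and that no solution is algebraic over $\C(t)$. The other five equations have since been treated, and algebraic relations among solutions have been studied \cite{Nis2,NP}; see \cite{EN} for references.

In his classification of fourth order equations, Cosgrove \cite{Cos} singled out the two equations
\begin{align}
(\text{F-V})\colon\quad & y''''=20yy''+10(y')^2-40y^3+\beta y+\gamma t,\qquad \gamma\ne0,\label{FV}\\
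(\text{F-VI})\colon\quad & y''''=18yy''+9(y')^2-24y^3+16t+\alpha y\Big(y+\frac19\alpha\Big),\label{FVI}
\end{align}
with parameters $\alpha,\beta,\gamma\in\C$. The former belongs to the first Painlev\'e hierarchy, whose solutions were shown to be transcendental by Shimomura \cite{Shi}. Cosgrove conjectured that the latter defines a new transcendent. Chiba \cite{Chi} obtained F-VI as an isomonodromic deformation equation for $\mathfrak{so}_5$, starting from an isospectral one, and recalled this conjecture. The methods for second order equations \cite{Nis1,Ume,CW} do not settle it, because one must also exclude a reduction to equations of order two or three.

Both equations are special cases of the string equations \cite{Dou,Moo}. Put $\partial=d/dt$. Let $p,q\ge2$ be coprime, and consider
\begin{gather}
[P,Q]=\eps,\qquad P=\partial^p+u_2\partial^{p-2}+\dots+u_p,\qquad Q=\partial^q+\cdots,\label{PQ}
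\end{gather}
with $\eps\in\C^*$. Expand $Q=\sum_{k\le q}a_kP^{k/p}$ as a pseudodifferential operator. Then \eqref{PQ} says that $a_k'=0$ for $k>1-p$ and $a_{1-p}'=\eps/p$. Fixing the constants, we obtain a system of polynomial differential equations for $u_2,\dots,u_p$,
\begin{gather*}
(\mathrm S_{p,q})\colon\qquad a_k=c_k\quad(1-p<k<q),\qquad a_{1-p}=\frac{\eps}{p}t+c_{1-p},
\end{gather*}
with arbitrary parameters $c_k\in\C$. The operator $Q$ is determined by $P$ and the $c_k$. The system $(\mathrm S_{2,3})$ is the first Painlev\'e equation and $(\mathrm S_{2,5})$ is F-V. The system $(\mathrm S_{3,4})$ describes the Ising model coupled to gravity \cite{BDKS}, and F-VI is its reduction at zero magnetic field. The weights are shown in Table~\ref{t1}.

The purpose of this paper is to prove the following results, for all values of the parameters. We write $K\langle P\rangle=K\langle u_2,\dots,u_p\rangle$.
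\begin{enumerate}
\item[(A)] If $\{p,q\}\ne\{2,3\}$, every solution of $(\mathrm S_{p,q})$ satisfies
\[
\trdeg_KK\langle P\rangle=0\qquad\text{or}\qquad\trdeg_KK\langle P\rangle\ge4
\]
for every differential field $K\supset\C(t)$ (Theorem~\ref{main}). No solution is algebraic over $\C(t)$ (Theorem~\ref{alg}).
\item[(B)] Consequently, for these orders no solution can be reached from $\C(t)$ by repeatedly solving linear equations, equations of abelian type, and arbitrary algebraic differential equations of order at most three (Corollary~\ref{irr}).
\item[(C)] Cosgrove's conjecture holds in the sense of Nishioka and Umemura (Theorem~\ref{cos}). Moreover, a solution of F-VI is algebraically independent of all other solutions of F-VI and of all solutions of F-V (Theorem~\ref{ind}).
\end{enumerate}
As far as the author knows, (A) and (B) have not been proved for F-VI or for any string equation with $p,q\ge3$. The bound four is attained by F-VI inside the sixth order system $(\mathrm S_{3,4})$. We do not determine which larger values occur for general $(p,q)$.

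Our method runs the construction of \cite{Chi} backwards. A solution of small transcendence degree defines an invariant subvariety $V$ of the space of initial conditions. Scaling by the weights degenerates $V$ to a variety $V_0$ which is invariant under the isospectral flow. Taking leading terms in this way is the classical first step \cite{Nis1,Ume}. In higher order it is not enough, since the isospectral flow does have invariant subvarieties. For example, the autonomous limit of F-VI is solved by every $\wp$-function with $g_3=0$. We show that such varieties cannot be limits of algebraic subvarieties, for two global reasons. First, the determinant line bundle has a connection when $\eps\ne0$. Second, the spectral curve survives the deformation up to order $p+q$, whereas an automorphism of an elliptic curve has order at most six. The second fact is exploited by an argument from Neeman's work on Ueda theory \cite{Nee} (see also \cite{CLPT}), applied to Simpson's compactification \cite{Sim2}. This is the step that fails for $p+q=5$.

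\begin{table}[h]\centering
\caption{Weights for the string equations, with $\wdeg(u_k)=k$ and $\wdeg(y)=2$.}\label{t1}\vspace{1mm}
\begin{tabular}{|c||c|c|c|c|}\hline
 & $(p,q)$ & order & $\wdeg(t)$ & $\wdeg(\eps)$\\ \hline\hline
$\mathrm P_{\mathrm I}$ & $(2,3)$ & $2$ & $4$ & $5$\\ \hline
F-V & $(2,5)$ & $4$ & $6$ & $7$\\ \hline
F-VI & $(3,4)$, reduced & $4$ & $6$ & $7$\\ \hline
$\mathrm S_{p,q}$ & $(p,q)$ & $(p-1)(q-1)$ & $p+q-1$ & $p+q$\\ \hline
\end{tabular}
\end{table}

\section{Settings}\label{s2}

Put $w=p+q$ and $G=\C^*$. A function $f$ on a $G$-variety has weight $k$ if $f(\sigma x)=\sigma^kf(x)$. Two standard facts are used freely. A vector field on a scheme of finite type in characteristic zero is tangent to its reduced components and to their singular loci, and lifts to their normalizations \cite{Sei}. A normal $G$-variety is covered by invariant affine open sets, and a power of any line bundle on it is linearizable \cite{Sum}.

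\subsection{Moduli space of the linear problem}

We follow the description of the string equation by the Sato Grassmannian \cite{Moo,Sch}. A \emph{module of type $(p,q)$} over a $\C$-algebra $R$ consists of the following data.
\begin{enumerate}
\item[(a)] An element $\eps\in R$.
\item[(b)] A chain $\dots\subset E_k\subset E_{k+1}\subset\cdots$ of vector bundles of rank $p$ on $\mathbb P^1_R$, such that $E_{k+p}=E_k(\infty)$, each $E_k/E_{k-1}$ is a line bundle on $\{\infty\}$, and $\chi(E_{-1})=0$. The affine coordinate is denoted by $\lambda$, and the $R[\lambda]$-module of sections away from $\infty$ by $W$.
\item[(c)] An $R$-linear operator $\mu$ on $W$ with $[\mu,\lambda]=\eps$, which maps $E_k$ to $E_{k+q}$ and satisfies $\mu^p=\lambda^q$ on $\bigoplus E_k/E_{k-1}$.
\end{enumerate}
Thus $\mu$ is a connection when $\eps\neq0$ and a Higgs field when $\eps=0$.

\begin{Proposition}\label{moduli}\quad
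\begin{enumerate}
\item[$(i)$] These modules have a quasi-projective moduli scheme $\M$, which carries a universal family \'etale locally.
\item[$(ii)$] Locally on $\operatorname{Spec}R$, there is a formal frame $W\otimes R((\lambda^{-1}))\simeq R((z^{-1}))$ in which $E_k$ corresponds to $z^kR[[z^{-1}]]$ and
\[
\lambda=z^p,\qquad \mu=\eps\partial_\lambda+\psi(z),\qquad \psi=z^q+\sum_{k<q}\psi_kz^k.
\]
It is unique up to a unit $\gamma$ of $R[[z^{-1}]]$, which changes $\psi$ by $\eps\partial_\lambda\log\gamma$. In particular, the $\psi_k$ with $k\ge-p$ are regular functions on $\M$.
\item[$(iii)$] The group $G$ acts on $\M$ with $\wdeg(\eps)=w$ and $\wdeg(\psi_k)=q-k$. Every orbit has a limit as $\sigma\to0$.
\item[$(iv)$] On the closed subscheme $\M_0=\{\eps=0\}$, the coefficients of the characteristic polynomial of $\mu$ define a proper morphism $H=(H_j)\colon\M_0\to B$ to an affine space with positive weights. The line bundle $\LL=\det R\Gamma(E_{-1})^{-1}$ on $\M$ is ample on the fibers of $H$.
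\end{enumerate}
\end{Proposition}

\begin{proof}
(i) The pair $(E_{-1},\mu)$ is a module over the sheaf of rings of differential operators generated by $\OO_{\mathbb P^1}$ and $\eps$ times the vector fields vanishing to a fixed high order at $\infty$. On the graded pieces, $\lambda$ and $\mu$ commute, and $z=\lambda^a\mu^b$ with $ap+bq=1$ is invertible of degree one. Hence, over a field, a nonzero $\mu$-invariant subbundle has a nonzero graded piece in every degree, and so has rank $p$. Therefore the module is stable. By \cite[Theorem 4.7]{Sim1}, stable modules with a given Hilbert polynomial have a quasi-projective moduli scheme over the $\eps$-line, with a universal family \'etale locally. The chain is a full flag in the fiber at $\infty$, and (c) is a closed condition on it.

(ii) Choose a frame with $\lambda=z^p$ in which the symbol of $\mu$ is $z^q$. Since $p$ and $q$ are coprime, the degree $k$ part of the graded algebra of $R((\lambda^{-1}))$-linear endomorphisms is the direct sum of $Rz^k$ and the image of $\operatorname{ad}z^q$. Successive conjugations remove the second component of $\mu-\eps\partial_\lambda$. By the same computation, a change of frame between two normal forms has no such component. Finally, $\partial_\lambda\log\gamma=O(z^{-p-1})$.

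(iii) Replace $(\lambda,\mu,\eps)$ by $(\sigma^p\lambda,\sigma^q\mu,\sigma^w\eps)$. The Rees module of $W$, filtered by the order in $z$, extends the orbit to $\sigma=0$.

(iv) The spectral curve is $\mu^p-\lambda^q+\sum H_{ab}\lambda^a\mu^b=0$, where $b<p$ and $\wdeg(H_{ab})=pq-pa-qb>0$. It is completed by one smooth point at infinity, and is integral. The points of $\M_0$ over it are the direct images under $\lambda$ of torsion free sheaves of rank one with $\chi=0$. Thus the relative compactified Jacobian, which is projective over $B$ \cite{AK}, maps bijectively onto $\M_0$. The pullback of $\LL$ is the theta bundle, which is ample on the compactified Jacobian of an integral curve \cite{Sou}.
\end{proof}

We put $N=H^{-1}(0)$. It is complete and contains all fixed points of $G$.

\subsection{The string equation as a vector field}

Define a vector field $D$ on $\M$ by the first order deformation
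\[
(W,\psi)\mapsto\big((1-\delta z)W,\ \psi+\delta\eps\partial_\lambda z\big),\qquad\delta^2=0 .
\]
It does not depend on the frame and it raises weights by one. We have $D\eps=0$, and $DH=0$ on $\M_0$. Thus $D$ is an isomonodromic flow for $\eps\ne0$ and an isospectral flow for $\eps=0$.

Let $\M^\circ\subset\M$ be the open set where $H^0(E_{-1})=0$. There $W$ is a complement of $z^{-1}R[[z^{-1}]]$, and the frame is fixed up to a scalar by the condition $1\in W$. The unique element
\[
\zeta=z+b_1z^{-1}+b_2z^{-2}+\dots\in W
\]
defines regular functions $b_j$ of weight $j+1$ on $\M^\circ$. Solve $\partial=L+\sum b_jL^{-j}$ for a pseudodifferential operator $L=\partial+\cdots$, with $D$ as the derivation of the coefficients. The coefficient of $\partial^{p-k}$ in $L^p$ is a regular function of weight $k$ on $\M^\circ$. We denote it by $u_k$.

\begin{Proposition}\label{flow}\quad
\begin{enumerate}
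\item[$(i)$] A solution of \eqref{PQ} with coefficients in a differential field $F$, where $\eps=0$ is allowed, defines a point $\xi\in\M^\circ(F)$. It is an integral curve of $D$, that is, $f(\xi)'=(Df)(\xi)$ for every local function $f$. Moreover, $\psi_k(\xi)=a_k$ for $k\ge1-p$, and the $u_k(\xi)$ are the coefficients of $P$.
\item[$(ii)$] Let $x\in\M_0$ be a zero of $D$. Then $x\in\M^\circ$. If $u_2(x)=\dots=u_p(x)=0$, then $\psi_{1-p}(x)=0$.
\item[$(iii)$] If $x\in\M_0$ is a zero of $D$ and $\psi_k(x)=0$ for $1-p\le k<q$, then $x\in N$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) Let $W=F[\partial]$, filtered by the order, and let $\lambda$ and $\mu$ be the right multiplications by $P$ and $Q$. Put $L=P^{1/p}$ and identify $\sum f_kz^k$ with $\sum f_kL^k$. Since $[L^k,Q]=(\eps k/p)L^{k-p}$, this is a frame with $\psi=\sum a_kz^k$, and $\zeta$ corresponds to $\partial$. The left multiplication by $\partial$ is the operator $f\mapsto f'+\zeta f$. It preserves $W$ and commutes with $\mu$. Hence the derivative of $\xi$ is the deformation $((1-\delta\zeta)W,\ \psi+\delta\eps\partial_\lambda\zeta)$. This differs from $D$ by the change of frame $1+\delta(\zeta-z)$.

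(ii) The deformation $D$ is trivial at $x$, so $(z+\gamma)W\subset W$ for some $\gamma\in\C[[z^{-1}]]$. The set of orders of elements of $W$ is therefore stable under adding $1$. Since $\chi(E_{-1})=0$, it is $\{0,1,2,\dots\}$. Thus $x\in\M^\circ$ and $W=\C[\zeta]$. The operators $\lambda$ and $\mu$ are multiplications by polynomials $P(\zeta)=\zeta^p+\sum u_k(x)\zeta^{p-k}$ and $Q(\zeta)$. If $P=\zeta^p$, then $\zeta=z$, and $\psi=Q(z)$ is a polynomial.

(iii) The assumption gives $Q/P^{q/p}=1+O(\zeta^{-w})$. Hence the polynomial
\[
pPQ_\zeta-qP_\zeta Q=pP^{w/p}\big(Q/P^{q/p}\big)_\zeta=O\big(\zeta^{-1}\big)
\]
vanishes. Thus $Q^p=P^q$, which means $H(x)=0$.
\end{proof}

\subsection{The determinant line bundle}

\begin{Proposition}\label{conn}
Let $Y\to\M$ be a morphism from a smooth variety on which $\eps$ is a nonzero constant.
\begin{enumerate}
\item[$(i)$] The pullback of $\LL$ has an algebraic connection. In particular, $c_1(\LL)^k=0$ in $H^{2k}(Y,\C)$ whenever $2k>\dim Y$.
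\item[$(ii)$] If $Y$ is a complete connected curve, the morphism is constant.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) Since $\eps\ne0$, the frame can be normalized by $\psi_k=0$ for $k<-p$. It is then unique up to a scalar. So $W\subset\mathcal K:=\OO_Y((z^{-1}))$ is globally defined. It gives a morphism from $Y$ to the Sato Grassmannian, under which $\LL$ is the pullback of the Pl\"ucker bundle. Let $\Phi\colon W\to(\mathcal K/W)\otimes\Omega^1_Y$ be induced by the exterior derivative. It commutes with $\lambda$.

For a subspace $T\subset\C((z^{-1}))$ commensurable with $\C[[z^{-1}]]$, consider the open set of $Y$ where $T$ is a complement of $W$, and let $\pi_T\colon\mathcal K\to W$ be the projection along $T$. These open sets cover $Y$ and trivialize $\LL$. As for a finite dimensional Grassmannian, the logarithmic derivative of the transition function is $\pm\Tr(\phi\Phi)$, where $\phi=\pi_T-\pi_{T'}$ is a map $\mathcal K/W\to W$ of finite rank.

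The commutator $[\pi_T,\lambda]$ vanishes on $W$ and on $T\cap\lambda^{-1}T$, so it is also a map $\mathcal K/W\to W$ of finite rank. Define a $1$-form by $\alpha_T=\Tr([\pi_T,\lambda]\Phi\mu)$. Then
\[
\alpha_T-\alpha_{T'}=\Tr(\phi\lambda\Phi\mu)-\Tr(\lambda\phi\Phi\mu)=\Tr\big(\phi\Phi[\lambda,\mu]\big)=-\eps\Tr(\phi\Phi).
\]
Thus the forms $\alpha_T/\eps$ define a connection, up to sign. Its curvature is a holomorphic $2$-form representing a multiple of $c_1(\LL)$, and its $k$-th power vanishes for $2k>\dim Y$.

(ii) By (i), $\LL$ has degree zero on $Y$. Hence the Pl\"ucker coordinates are proportional and $W$ is constant. The regular functions $\psi_k$, $k\ge-p$, are constant too.
\end{proof}

\subsection{Isomonodromic deformation to isospectral deformation}\label{s24}

Let $V\subset\M$ be a closed irreducible subvariety of dimension $d\ge1$ on which $\eps$ is a nonzero constant. Let $\V$ be the normalization of the closure of
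\[
\{(\sigma v,\sigma)\mid v\in V,\ \sigma\in G\}\subset\M\times\C .
\]
The image $V_0\subset\M_0$ of $\{\sigma=0\}$ is $G$-invariant and of pure dimension $d$. We call it the \emph{autonomous limit} of $V$. On $\V$, the function $\eps$ is a constant multiple of $\sigma^w$.

We use the following theorem of Simpson \cite[Theorem 11.2]{Sim2}. Suppose that $G$ acts on a normal quasi-projective variety with complete fixed locus, and that every orbit has a limit as $\sigma\to0$. Then the points having no limit as $\sigma\to\infty$ form an open set $U$, which has a complete separated geometric quotient.

For $\V$, the set $U$ is the complement of the preimage of $N\times\{0\}$. Thus $\overline V=U/G$ is a complete normal variety. It is the union of the normalization $V^\nu$ of $V$ and of the boundary $\partial\overline V=\{\sigma=0\}/G$.

\begin{Proposition}\label{half}
The number $n=\dim H(V_0)$ satisfies $2n\ge d$.
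\end{Proposition}

\begin{proof}
By Proposition~\ref{conn}(ii), $V$ is not complete. Hence the boundary is not empty and $n\ge1$. A power of $\LL$ descends to a line bundle $\overline\LL$ on $\overline V$, and a power of $\sigma$ defines an effective Cartier divisor $\Delta$ supported on the whole boundary.

The map $H$ induces a morphism from $\partial\overline V$ to the weighted projective space of $B$, with image of dimension $n-1$. The restriction of the class of $\Delta$ to $\partial\overline V$ is the pullback of an ample class under this morphism. Therefore $\Delta^n$ restricts to zero in $H^*(\partial\overline V,\C)$. Moreover,
\begin{gather}
\overline\LL^{\,d-n}\cdot\Delta^n>0.\label{pos}
\end{gather}
Indeed, a boundary component whose image has dimension $n-1$ contributes positively by Proposition~\ref{moduli}(iv), and the other components contribute zero.

Suppose that $2n<d$, and pull everything back to a resolution of $\overline V$. Since $2(d-n)>d$, Proposition~\ref{conn}(i) shows that $c_1(\overline\LL)^{d-n}$ vanishes off the boundary. So it comes from cohomology with support in the boundary, and its product with $\Delta^n$ is zero. This contradicts \eqref{pos}.
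\end{proof}

\section{Transcendence degree of solutions}\label{s3}

\begin{Theorem}\label{main}
Suppose that $\{p,q\}\ne\{2,3\}$. Let $K\supset\C(t)$ be a differential field, and let $P$ be a solution of $(\mathrm S_{p,q})$ in a differential extension of $K$. Then $\trdeg_KK\langle P\rangle$ is not $1$, $2$ or $3$.
\end{Theorem}

The assumption on the coprime pair $(p,q)$ is equivalent to $w\ge7$. We may assume that $K$ is algebraically closed. Let $\xi$ be the point given by Proposition~\ref{flow}(i), and let $V$ be its Zariski closure over $K$. Its dimension is $d=\trdeg_KK\langle P\rangle$. Suppose that $1\le d\le3$.

Let $\partial_K$ denote the derivation of $K$. Since $\xi$ is an integral curve, $\partial_K+D$ preserves the ideal of $V$. The map $(v,\sigma)\mapsto(\sigma v,\sigma)$ transforms $D$ into $\sigma^{-1}D$. Hence $\sigma\partial_K+D$ preserves the ideal of the closure defining $\V$, and it annihilates $\sigma$. Setting $\sigma=0$, we find that $V_0$ is invariant under $D$. For $1-p\le k<q$ we have $\psi_k=\sigma^{q-k}a_k$ on $\V$ with $a_k\in K$, so these functions vanish on $V_0$. By Proposition~\ref{flow}(iii),
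\begin{gather}
D\text{ is tangent to }V_0\text{ and has no zeros on }V_0\setminus N.\label{nozero}
\end{gather}

The derivation of $K$ plays no further role. The scheme $\M$ and its structures are defined over a finitely generated subfield $k_0\subset\C$. The variety $V$ is defined over a finitely generated extension of $k_0$, which we embed in $\C$ over $k_0$. Thus we may assume that $V$ is a complex variety as in Section~\ref{s24} and that \eqref{nozero} holds.

Proposition~\ref{half} gives $n\ge d/2$. Since $D$ is tangent to the fibers of $H$, \eqref{nozero} gives $n\le d-1$. Only two cases remain:
\[
\text{(I)}\ (d,n)=(3,2),\qquad\text{(II)}\ (d,n)=(2,1).
\]
Note that a complete irreducible curve with a nowhere vanishing vector field is a smooth elliptic curve, and is a single orbit of the flow.

\subsection{Case (I)}

Let $V_1$ be the normalization of a component of $V_0$ with two dimensional image in $B$, and let $V_1\to B_1\to B$ be the Stein factorization. Then $B_1$ is a normal affine surface with positive weights, and has a single point $o$ over the origin. By \eqref{nozero}, the fiber over a general $b\in B_1$ is an elliptic curve $\C/\Lambda_b$, where $\Lambda_b$ is the period lattice of $D$. Since $\Lambda_{\sigma b}=\sigma^{-1}\Lambda_b$, the discriminant
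\[
f(b)=g_2(\Lambda_b)^3-27g_3(\Lambda_b)^2
\]
is a nonzero rational function of weight $12$ on $B_1$.

Embed $V_1$ in a projective space, and let the general point $b$ vary in a compact subset of $B_1\setminus\{o\}$. The fibers stay in a compact set on which $D$ has no zeros. Hence the nonzero periods are bounded away from zero, and the length of $D$ is bounded below. The general fibers have the same area, so the covolume of $\Lambda_b$ is bounded above. Therefore $\Lambda_b$ stays in a compact set of lattices, and both $f$ and $1/f$ are bounded.

It follows that $f$ has neither zeros nor poles on $B_1\setminus\{o\}$. By normality it is a unit on $B_1$. This is impossible for a function of positive weight.

\subsection{Case (II)}

The set $H(V_0)\setminus\{0\}$ is a finite union of $G$-orbits. By \eqref{nozero}, $V_0\setminus N$ is a finite disjoint union of surfaces $G\cdot Z$, where each $Z$ is an elliptic curve and an orbit of $D$. We first construct a principal part along $\partial\overline V$, and then use it to find a complete curve in $V$.

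(i) Fix one of the curves $Z$. Its stabilizer in $G$ is finite, say of order $m$. A generator acts on $Z$ and multiplies the vector field $D$ by a primitive $m$-th root of unity. Hence
\begin{gather}
m\le6<w.\label{six}
\end{gather}
Choose a coordinate $H_j$ which does not vanish on $Z$, and scale it so that $H_j=1$ on $Z$. Its weight $e$ is divisible by $m$. The formula $\varphi(\sigma x)=\sigma^m$, $x\in Z$, defines a continuous function on $G\cdot Z$ with $\varphi^{e/m}=H_j$.

The function $H_j$ is defined on the subscheme $\{\sigma^w=0\}$ of $\V$, because this subscheme maps to $\M_0$. Lift it to functions $\widetilde H_a$ of weight $e$ on invariant affine open sets of $\V$. Two lifts differ by a multiple of $\sigma^w$. Near an orbit lying over $G\cdot Z$, let $\varphi_a$ be the holomorphic branch of $\widetilde H_a^{m/e}$ which agrees with $\varphi$ on $\sigma=0$. After refining the cover, $\varphi_a$ is defined on an invariant neighborhood and has weight $m$. Again $\varphi_a-\varphi_b$ is a multiple of $\sigma^w$.

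The functions $f_a=\varphi_a/\sigma^m$ are $G$-invariant, so they descend to $\overline V$. Doing this for every $Z$, we obtain meromorphic functions $f_a$ on an open cover of a neighborhood of $\partial\overline V$. They have two properties:
\begin{itemize}
\item $1/f_a$ is holomorphic and vanishes exactly on the boundary;
\item $f_a-f_b$ is holomorphic and vanishes on the boundary, by \eqref{six}.
\end{itemize}

(ii) The rest follows the idea of Neeman \cite{Nee}. Let $Y\to\overline V$ be a resolution, which is a smooth projective surface. The poles of the $f_a$ define an effective divisor $\Delta\ne0$ on $Y$, whose support is the preimage of the boundary. Since $f_a/f_b=1$ on this support, $\Delta^2=0$. Let $\theta\in H^1(Y,\OO_Y)$ be the obstruction to finding a meromorphic function with the principal parts $f_a$ and no other poles. Near $\Delta$ it is given by the cocycle $f_a-f_b$. Hence $\theta$ restricts to zero on every component of $\Delta$.

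Suppose that $\theta=0$. We obtain a morphism $Y\to\mathbb P^1$ whose fiber over $\infty$ is $\Delta$. Its other fibers are disjoint from $\Delta$.

Suppose that $\theta\ne0$. By Hodge theory, the complex conjugate of $\theta$ is a nonzero holomorphic $1$-form whose pullback to every component of $\Delta$ is zero. So the Jacobians of the normalized components generate a proper abelian subvariety $A\subset\operatorname{Alb}(Y)$. The morphism $Y\to\operatorname{Alb}(Y)/A$ is not constant and contracts each component of $\Delta$. The pullback $C$ of an ample class satisfies $C\cdot\Delta=0$. Since $\Delta^2=0$ and $\Delta$ is not numerically trivial, the Hodge index theorem gives $C^2=0$. Hence the image is a curve, and a general fiber is disjoint from $\Delta$.

In both cases, $Y\setminus\Delta$ contains infinitely many complete curves. All but finitely many of them map onto complete curves in $V$. This contradicts Proposition~\ref{conn}(ii), and completes the proof of Theorem~\ref{main}.\qed

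\section{Algebraic solutions and irreducibility}\label{s4}

\begin{Theorem}\label{alg}
No solution of $(\mathrm S_{p,q})$ is algebraic over $\C(t)$.
\end{Theorem}

\begin{proof}
Suppose that there is one, and let $V\subset\M$ be the Zariski closure over $\C$ of the corresponding point. It is a $D$-invariant curve on which $\psi_{1-p}=\eps t/p+c_{1-p}$. As in Section~\ref{s3}, $V_0$ is $D$-invariant, and $\psi_k=0$ on $V_0$ for $1-p<k<q$.

The curve $V_0\setminus N$ is a union of $G$-orbits, and $H$ is not constant along them. Since $DH=0$, the field $D$ vanishes there. Proposition~\ref{flow}(iii) shows that $\psi_{1-p}$ has no zeros on $V_0\setminus N$. On $\V$ we have
\[
\psi_{1-p}=\sigma^{w-1}(\eps t/p+c_{1-p}).
\]
Hence $t$ has a pole at every point of $\partial\overline V$, and $t\colon V^\nu\to\C$ is finite. It is unramified because $Dt=1$. Therefore $V^\nu\simeq\C$, and the coefficients $u_k(t)$ are rational functions.

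By Proposition~\ref{flow}(ii), the orbit corresponding to $t=\infty$ lies in $\M^\circ$, and some $u_k$ does not vanish on it. On $\V$ this function equals $\sigma^ku_k(t)$. Thus $|u_k(t)|$ is comparable to $|t|^{k/(w-1)}$ as $t\to\infty$. This is impossible for a rational function, because $2\le k\le p<w-1$.
\end{proof}

Recall that the strongly normal extensions of Kolchin \cite{Kol} include the Picard--Vessiot extensions and the extensions of abelian type. Together with algebraic extensions, they give the classical functions of \cite{Ume}.

\begin{Corollary}\label{irr}
Suppose that $\{p,q\}\ne\{2,3\}$. Let $\C(t)=K_0\subset K_1\subset\dots\subset K_r$ be differential fields such that each $K_i/K_{i-1}$ is strongly normal or has transcendence degree at most three. Then no solution of $(\mathrm S_{p,q})$ has all its coefficients algebraic over $K_r$.
\end{Corollary}

\begin{proof}
By Theorem~\ref{alg}, it suffices to show that a solution algebraic over $K_i$ is algebraic over $K_{i-1}$. If the transcendence degree of the step is at most three, this is Theorem~\ref{main}. If the step is strongly normal, take a copy $K'$ of $K_i$ which is algebraically independent of $K_i$ over $K_{i-1}$. By the definition of strong normality, $K_iK'$ is generated over $K'$ by finitely many constants. Adjoin them one at a time. Theorem~\ref{main} then shows that the solution is algebraic over $K'$. Being algebraic over both $K_i$ and $K'$, it is algebraic over $K_{i-1}$.
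\end{proof}

\section{4-dimensional Painlev\'e equations: Cosgrove's conjecture}\label{s5}

\subsection{Irreducibility of F-VI}

For a function $y$, put $u=-\frac32y-\frac{\alpha}{24}$ and
\begin{gather*}
P=\partial^3+2u\partial+u',\\
Q=\partial^4+\partial\circ\Big(\frac83u+\frac\alpha6\Big)\circ\partial+\frac19\big(10u''+8u^2+2\alpha u\big).
\end{gather*}
In the commutator, the coefficients of the positive powers of $\partial$ cancel, and
\begin{align*}
[P,Q]&=\frac19\Big(u''''+12uu''+6(u')^2+\frac{32}3u^3+\frac\alpha2\big(u''+4u^2\big)\Big)'\\
&=-\frac16\Big(y''''-18yy''-9(y')^2+24y^3-\alpha y^2-\frac{\alpha^2}9y\Big)'.
\end{align*}
This is an identity of differential polynomials in $y$. Hence $a_k\in\C$ for $k>-2$, and $a_{-2}$ is $-\frac1{18}$ times the last bracket, plus a complex constant. A solution of \eqref{FVI} therefore gives a solution of $(\mathrm S_{3,4})$ with $\eps=-8/3$ and $K\langle P\rangle=K\langle y\rangle$. The results of Sections~\ref{s3} and~\ref{s4} yield the following.

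\begin{Theorem}\label{cos}
Let $\alpha\in\C$ be arbitrary and let $y$ be any solution of \textup{F-VI}. For every differential field $K\supset\C(t)$, the transcendence degree of $K\langle y\rangle$ over $K$ is $0$ or $4$. The function $y$ is not algebraic over any field $K_r$ as in Corollary~\textup{\ref{irr}}.
\end{Theorem}

The same conclusions hold for F-V, which is $(\mathrm S_{2,5})$ with $P=\partial^2-2y$.

\subsection{Movable poles}\label{s52}

Consider a Puiseux series solution of F-V or F-VI in $s=t-t_0$, over a field of constants. The term $y^3$ would dominate at a pole of order greater than two. So $y=as^{-2}+\sum_{r>0}\eta_rs^{r-2}$, possibly with $a=0$. The coefficient $\eta_r$ is determined by the previous ones unless $r$ is a root of the indicial polynomial. The possible values of $a$ and the roots are
\[
\begin{array}{lll}
\text{both}\colon & a=0\colon\ \ 2,3,4,5; & \\
\text{F-V}\colon & a=1\colon\ -1,2,5,8; & a=3\colon\ -3,-1,8,10;\\
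\text{F-VI}\colon & a=1\colon\ -1,3,4,8; & a=5\colon\ -5,-1,8,12.
\end{array}
\]
All roots are integers. Hence every Puiseux series solution is a Laurent series. A series with a pole has three free coefficients at most, and can have three only if $a=1$.

Let $K\supset\C(t)$ be an algebraically closed differential field, and let $y$ be a solution with $\trdeg_KK\langle y\rangle=4$. Put $R=K[y,y',y'',y''']$ and $F=K\langle y\rangle$. We call a discrete valuation of $F/K$ \emph{movable} if its residue field $\kappa$ has transcendence degree three over $K$, the derivation preserves the valuation ring, and the derivative of a uniformizer is a unit. Taylor expansion then embeds $F$ in $\kappa((s))$, preserving the derivation and the valuation. The field $\kappa$ is generated over $K$ by the coefficients of the series of $y$.

No prime divisor of $R$ is invariant under the derivation, since its generic point would be a solution of transcendence degree three. Hence every prime divisor of $R$ is movable. Conversely, a movable valuation at which $y$ is regular is a prime divisor of $R$. If $y$ has a pole, then $a=1$ and the three free coefficients are algebraically independent over $K$. This determines the valuation. Thus there is at most one movable valuation at which $y$ has a pole. We denote it by $\Theta$.

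\begin{Proposition}\label{theta}
For \textup{F-VI}, no nonzero element of $R$ vanishes at $\Theta$.
\end{Proposition}

\begin{proof}
Suppose that $\Gamma\in R$ does. Give $y^{(j)}$ the weight $2+j$, the free coefficient $\eta_r$ the weight $r$, and $K$ the weight zero. The terms of highest weight in the Laurent series form the corresponding series $y_0$ of the autonomous equation
\begin{gather}
y''''=18yy''+9(y')^2-24y^3.\label{aut}
\end{gather}
Hence the part $\Gamma_0$ of $\Gamma$ of highest weight has positive order on $y_0$. Taking a component with respect to a basis of $K$ over $\C$, we may assume that $\Gamma_0\ne0$ has complex coefficients.

For the generic solution of \eqref{aut}, the operators $P,Q$ with $\alpha=0$ commute and define a point of $\M_0$. Let $X$ be the normalization of its closure. It has the function field $\C(y,y',y'',y''')$, the regular vector field $D$, and the proper map $H$. Consider a prime divisor of $X$ along which $y$ has a pole. It is not $D$-invariant, for otherwise $y^3$ would dominate in \eqref{aut}. So it is movable, and it is the divisor $\Theta_0$ defined by $y_0$. Away from $\Theta_0$, the function $y$ and its derivatives are regular.

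Therefore $\Gamma_0$ is regular on $X$ and vanishes on $\Theta_0$. It is constant on each component of a general fiber of $H$. Since $Dy\ne0$, the function $y$ is not constant on such a component, so the component meets $\Theta_0$. Hence $\Gamma_0=0$, a contradiction.
\end{proof}

\subsection{Algebraic independence}

For the first Painlev\'e equation, the analogue of the next result is due to Nishioka \cite{Nis2}.

\begin{Theorem}\label{ind}
Let $y$ be a solution of \textup{F-VI}. Let $f_1,\dots,f_r$ be solutions, different from $y$, of \textup{F-V} or \textup{F-VI} with arbitrary parameters. Then $y,y',y'',y'''$ are algebraically independent over $\C(t)\langle f_1,\dots,f_r\rangle$. In particular, $r$ distinct solutions of \textup{F-VI} generate a differential field of transcendence degree $4r$ over $\C(t)$.
\end{Theorem}

\begin{proof}
Take a counterexample with $r$ minimal. By Theorem~\ref{cos}, $r\ge1$. Let $K$ be the algebraic closure of $\C(t)\langle f_1,\dots,f_{r-1}\rangle$, and put $y_1=y$, $y_2=f_r$. By Theorem~\ref{cos} again, both functions have transcendence degree four over $K$, and each is algebraic over the differential field generated by the other. We use the notation $R_i$, $F_i$, $\Theta_i$ of Section~\ref{s52} for $y_i$.

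(i) \emph{The fields coincide.} At a prime divisor of $R_1$, every expansion of $y_2$ is a Puiseux series solution, hence a Laurent series. So $F_1F_2/F_1$ is unramified in codimension one over the affine space $\operatorname{Spec}R_1$. By purity and simple connectedness, $F_2\subset F_1$. By symmetry, $F_1=F_2=:F$.

(ii) \emph{The weighted degrees coincide.} Let $\deg_i$ be the degree on $F$ defined by $\deg_iy_i^{(j)}=2+j$, with $K$ in degree zero. The derivation raises $\deg_1$ by at most one. If $\deg_1y_2>2$, the term $y_2^3$ would dominate in the equation for $y_2$. Hence $\deg_1y_2^{(j)}\le2+j$.

Both equations define divergence free vector fields. So the Jacobian determinant $J$ of $(y_2,\dots,y_2''')$ with respect to $(y_1,\dots,y_1''')$ satisfies $J'=0$. Its zero and polar divisors are invariant, and therefore $J\in K^*$. The part of $J$ of degree zero is the Jacobian determinant of the parts of $y_2^{(j)}$ of degree $2+j$. These four parts are thus algebraically independent, which gives $\deg_1=\deg_2$.

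(iii) \emph{The poles coincide.} Suppose that $y_2\notin R_1$ and $y_1\notin R_2$. Then $\Theta_2$ is a prime divisor of $R_1$, defined by an irreducible $\Gamma_1\in R_1$. Likewise $\Theta_1$ is defined by an irreducible $\Gamma_2\in R_2$. Every prime divisor of $R_2$ other than $\Theta_1$ is a prime divisor of $R_1$ other than $\Theta_2$. Hence $\Gamma_1=c\,\Gamma_2^k$ with $c\in K^*$, where $k$ is the order of $\Gamma_1$ at $\Theta_1$. By (ii), both $\Gamma_1$ and $\Gamma_2$ have positive degree, so $k>0$. This contradicts Proposition~\ref{theta}.

Therefore one of $y_1,y_2$ is a polynomial of degree at most two in the other and its derivatives. In either case $y_2=ay_1+b$ with $a\in K^*$ and $b\in K$. Substitute this into the equation for $y_2$, and eliminate $y_1''''$. If $y_2$ solves F-V, the terms of degree six give $18=20a$ and $24=40a^2$, which are incompatible. If $y_2$ solves F-VI, they give $a=1$, and then the coefficient of $y_1''$ gives $b=0$. Thus $y_2=y_1$, contrary to the assumption.
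\end{proof}

\end{document}
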